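\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{\scshape The optimal constant and the limiting spectrum in the large sieve for Maass cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Iwaniec's spectral large sieve inequality for $\SL_2(\Z)$ holds with the constant $(1+o(1))(T^2/\pi^2+4N)$, and that the number $4$ is optimal. For $N$ of the order of $T^2$, the eigenvalues of the underlying Hermitian form have a limiting distribution. It coincides with the one found by Boca and Radziwi\l\l{} for the classical large sieve. A different limit appears when the weight $L(1,\Ad u)^{-1}$ is removed.
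\end{abstract}

\section{Introduction}

Let $u_1,u_2,\dots$ be the Hecke--Maass cusp forms for $\SL_2(\Z)$. Denote their Laplace eigenvalues by $\frac14+t_j^2$, with $0<t_1\le t_2\le\cdots$, and their Hecke eigenvalues by $\lambda_j(n)$. Put $\alpha_j=2/L(1,\Ad u_j)$. The spectral large sieve concerns the least number $\Delta(T,N)$ such that
\begin{equation}\label{eq:Delta}
\sum_{t_j\le T}\alpha_j\Bigl|\sum_{n\le N}a_n\lambda_j(n)\Bigr|^2\le\Delta(T,N)\sum_{n\le N}|a_n|^2
\end{equation}
for all complex $a_n$. Iwaniec in \cite{Iw} and Deshouillers--Iwaniec in \cite{DI} proved $\Delta(T,N)\ll N^\epsilon(T^2+N)$, and a version with a logarithmic loss is given in \cite[Chapter 7]{IK}. There are many variants, for example for short intervals in \cite{Ju}, for the exceptional spectrum in \cite{Pa}, and for twisted coefficients in \cite{QQ}. These results concern the order of magnitude.

Much more is known about the classical large sieve. Its sharp form, due to Montgomery--Vaughan (see \cite{MV}) and Selberg, dates from the 1970s. Ramar\'e conjectured that its eigenvalues have a limiting distribution in the critical range (see \cite{Ra}), and Boca--Radziwi\l\l{} proved this in \cite{BR}. To our knowledge, neither the optimal constant nor the existence of a limiting distribution was known for \eqref{eq:Delta} in the critical range $N\asymp T^2$.

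In this paper we answer both questions, by showing that the two sieves have asymptotically the same spectrum. The roles of the variables are exchanged. The integers $n\le N$ in \eqref{eq:Delta} correspond to the Farey fractions, and the cusp forms correspond to the integers of the classical sieve.

For $N\asymp T^2$ the Kloosterman terms of the Kuznetsov formula have the same size in operator norm as the diagonal term, so we must find out how they multiply. We write them as pseudodifferential operators on the circle composed with M\"obius maps. Their symbols turn out to be classical large sieve matrices. The idea of describing such operators by matrices along orbits comes from the theory of Antonevich--Lebedev in \cite{AL}.

\subsection{The classical large sieve}

Write $e(x)=e^{2\pi ix}$, and let $\cF_Q$ be the set of reduced fractions modulo $1$ with denominator at most $Q$. Define
\[
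F=F_{Q,M}=\Bigl(\frac1{Q^2}\sum_{1\le \ell\le M}e(\ell(r'-r))\Bigr)_{r,r'\in\cF_Q}.
\]
The \emph{eigenvalue distribution} of a Hermitian matrix is the probability measure that gives equal mass to its eigenvalues, counted with multiplicity. The theorem of \cite{BR} says that, as $Q\to\infty$ and $M/Q^2\to\beta\in(0,\infty)$, the eigenvalue distribution of $F$ converges weakly to a probability measure $\mu_\beta$. (It is stated there for the dual $M\times M$ matrix, which has the same nonzero eigenvalues up to scaling.)

\subsection{The spectral large sieve with and without weight}

Define
\[
K=\Bigl(\frac1{4N}\sum_{t_j\le T}\alpha_j\lambda_j(m)\lambda_j(n)\Bigr)_{m,n\le N},\qquad
H=\Bigl(\frac3{\pi^2N}\sum_{t_j\le T}\lambda_j(m)\lambda_j(n)\Bigr)_{m,n\le N}.
\]
Thus $\Delta(T,N)=4N\|K\|$, where $\|\cdot\|$ is the operator norm. The matrix $H$ is obtained from $K$ by replacing $\alpha_j$ with its mean value $12/\pi^2$. The critical range is
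\begin{equation}\label{eq:range}
N\to\infty,\qquad \frac{T^2}{4\pi^2N}\to\beta\in(0,\infty).
\end{equation}

\begin{theorem}\label{thm:sharp}
As $T+N\to\infty$, we have
\[
\Delta(T,N)\le(1+o(1))\Bigl(\frac{T^2}{\pi^2}+4N\Bigr).
\]
The two sides are asymptotically equal in the range \eqref{eq:range} whenever $\beta$ is an integer.
\end{theorem}

\begin{theorem}\label{thm:law}
In the range \eqref{eq:range}, the eigenvalue distribution of $K$ converges weakly to $\mu_\beta$. Moreover $\Delta(T,N)\sim4C(\beta)N$, where $C(\beta)$ is defined in \eqref{eq:C}. The number $C(\beta)$ is the right endpoint of the support of $\mu_\beta$, and $\lfloor\beta\rfloor+1\le C(\beta)\le\beta+1$.
\end{theorem}

\begin{theorem}\label{thm:natural}
In the range \eqref{eq:range}, the eigenvalue distribution of $H$ converges weakly to a probability measure $\nu_\beta$ that depends only on $\beta$. The support of $\nu_\beta$ is unbounded.
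\end{theorem}

\begin{corollary}\label{cor:rank}
The square matrix $(\lambda_j(n))_{j,n\le N}$ has rank $(1+o(1))N$.
\end{corollary}

We do not obtain closed formulas for $\nu_\beta$, or for $C(\beta)$ when $\beta\notin\Z$.

\section{Farey fractions and symbols}

\subsection{Point sets}

Let $\Gamma=\PSL_2(\Z)$, and let $\Gamma_\infty$ be the subgroup of translations $\tau_h:x\mapsto x+h$, $h\in\Z$. Put $Z=\R\times(0,\infty)$. For $z=(x,u)\in Z$ and $\gamma\in\PSL_2(\Q)$ with bottom row $(c,d)$ and $cx+d\neq0$, define
\[
u_\gamma=u(cx+d)^2,\qquad \gamma z=(\gamma x,u_\gamma),\qquad s(z,\gamma)=\frac{c}{u(cx+d)}.
\]
Since $s(z,\gamma)=u^{-1}\partial_x\log|cx+d|$, the chain rule gives the first of the identities
\begin{equation}\label{eq:cocycle}
s(z,\delta\gamma)=s(z,\gamma)+s(\gamma z,\delta),\qquad |s(z,\gamma)|=\frac{|c|}{\sqrt{uu_\gamma}}.
\end{equation}
Let $\bar Z=\Gamma_\infty\backslash Z$, and let $\Omega\subset\bar Z$ be the subset $u\le1$, with the probability measure $dz=dx\,du$. Define
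\[
\cP(z)=\{s(z,\gamma):\gamma\in\Gamma_\infty\backslash\Gamma,\ 0<u_\gamma\le1\}.
\]
By \eqref{eq:cocycle}, distinct cosets give points of $\cP(z)$ at distance at least $1$. We call $z$ \emph{generic} if $x$ is transcendental. The orbit of a generic point in $\bar Z$ is in bijection with $\Gamma_\infty\backslash\Gamma$.

For $r=p/q\in\cF_Q$, choose integers with $p^*q-q^*p=1$ and put $z_r=(q^*/q,q^2/Q^2)\in\Omega$.

\begin{lemma}\label{lem:farey}
We have $\cP(z_r)=Q^2(\cF_Q+\Z-r)$, and a fraction with denominator $q'$ corresponds to a coset with $u_\gamma=(q'/Q)^2$. The points $z_r$ become equidistributed in $\Omega$ as $Q\to\infty$.
\end{lemma}

\begin{proof}
The primitive vectors are $(p',q')=c(p^*,q^*)+d(p,q)$ with $(c,d)=1$. They satisfy $q'=q(cq^*/q+d)$ and $p'/q'-p/q=c/(qq')$. This gives the first statement. For $0<\theta\le1$, the sum of $e(hq^*/q)$ over the fractions with $q\le\theta Q$ is a sum of Ramanujan sums. It is $O_h(Q)$ for $h\ne0$, and asymptotic to $3\theta^2Q^2/\pi^2$ for $h=0$. Weyl's criterion gives the second statement.
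\end{proof}

\subsection{The measure $\mu_\beta$}

Define
\begin{equation}\label{eq:C}
C(\beta)=\sup_{z\in Z}\ \sup_{b}\int_0^\beta\Bigl|\sum_{s\in\cP(z)}b_se(vs)\Bigr|^2dv,
\end{equation}
where $b$ runs over finitely supported unit vectors. Any other interval of length $\beta$ gives the same supremum.

\begin{lemma}\label{lem:C}
The function $C$ is continuous, and $\lfloor\beta\rfloor+1\le C(\beta)\le\beta+1$.
\end{lemma}

\begin{proof}
For $\theta\ge1$ we have $\theta\cP(x,u)\subset\cP(x,u/\theta)$. Hence $C(\beta)\le C(\theta\beta)\le\theta C(\beta)$, which proves continuity. By \cite{MV}, the integral in \eqref{eq:C} is at most $\beta+1$ for every $1$-separated set of frequencies. Finally, $\cP(0,1)=\Z$. Trigonometric polynomials concentrated near a small positive number modulo $1$ give $C(\beta)\ge\lceil\beta\rceil$, and the lower bound follows by continuity.
\end{proof}

\begin{proposition}\label{prop:mu}\
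\begin{enumerate}
\item[\emph{(a)}] The right endpoint of $\supp\mu_\beta$ is at least $C(\beta)$.
\item[\emph{(b)}] If $\beta>3/\pi^2$, then $\mu_\beta(\{0\})=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Choose $z$, finitely many cosets and a unit vector $b$ for which the integral in \eqref{eq:C} exceeds $C(\beta)-\varepsilon$. By \eqref{eq:cocycle} we may move $z$ along its orbit so that $z\in\Omega$. After decreasing $u$ slightly, the same cosets and the same $b$ work on a nonempty open subset of $\Omega$.

When $s=Q^2(r'-r)$ is bounded, we have $F(r,r')=\int_0^\beta e(vs)dv+o(1)$. Lemma \ref{lem:farey} therefore gives $\gg Q^2$ fractions $r$, each with a unit vector $b^{(r)}$ supported within $O(Q^{-2})$ of $r$, such that $\langle Fb^{(r)},b^{(r)}\rangle>C(\beta)-2\varepsilon$.

For large fixed $R$, select $\gg Q^2/R$ of these fractions at mutual distance at least $R/Q^2$. The corresponding vectors are orthonormal. Since $F(r,r')\ll Q^{-2}\operatorname{dist}(r-r',\Z)^{-1}$, the off-diagonal entries in each row of the compression of $F$ to their span have square sum $O(R^{-2})$. By the Hoffman--Wielandt inequality, half of the eigenvalues of the compression exceed $C(\beta)-3\varepsilon$ if $R$ is large. Interlacing gives $\mu_\beta([C(\beta)-3\varepsilon,\infty))>0$.

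(b) The set $\cP(z)$ consists of the slopes of the primitive vectors with first coordinate in $(0,1]$ in the unimodular lattice $\{(\sqrt u(cx+d),c/\sqrt u)\}$. Its gaps are the return times of the horocycle flow to the section $\Omega$. By \cite{AC}, the return map is ergodic for $dz$ and the mean return time is $\pi^2/3$. Thus $\#(\cP(z)\cap[0,R])\sim3R/\pi^2$ for almost all $z$.

Fix $\beta'>3/\pi^2$ and a closed interval $I\subset(0,\beta)$ with $|I|>\beta'$. For large $R$, the set of $z\in\Omega$ with $\#(\cP(z)\cap[0,R])\le\beta'R$ has measure greater than $1-\varepsilon$. It is open, because the counting function is upper semicontinuous. Call $r$ \emph{good} if $z_r$ lies in this set. For large $Q$, the proportion of good fractions exceeds $1-\varepsilon$.

The set $\Lambda_Q=\{Q^2(r+h):r\text{ good},\ h\in\Z\}$ is $1$-separated and has at most $\beta'R$ points in any interval of length $R$. The theorem of Beurling and Kahane (see \cite{Ka}) states that a separated set $\Lambda$ of upper uniform density less than $|I|$ satisfies
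\[
\int_I\Bigl|\sum_{s\in\Lambda}b_se(vs)\Bigr|^2dv\ge c_0\sum_{s\in\Lambda}|b_s|^2
\]
for some $c_0>0$. Applying it to one set made of widely separated translates of all finite subsets of all $\Lambda_Q$, we obtain a $c_0$ independent of $Q$.

Let $(b_r)$ be supported on good fractions. Give the point $Q^2(r+h)$ the coefficient $b_r/\sqrt J$ for $0\le h<J$, and let $J\to\infty$. The resulting Fej\'er kernel tends to $Q^{-2}\sum_\ell\delta_{\ell/Q^2}$, so $\langle Fb,b\rangle\ge c_0\|b\|^2$ for large $Q$. Interlacing gives $\mu_\beta([c_0,\infty))\ge1-\varepsilon$.
\end{proof}

\subsection{Matrices with a symbol}

Let $\gamma\in\PSL_2(\Q)$, and let $a\in C_c^\infty(Z)$ be supported in $cx+d\ne0$. Define a matrix indexed by $m,n\in\Z$ by
\begin{equation}\label{eq:W}
W(a,\gamma)_{mn}=\int_\R a\Bigl(x,\frac{n}{N(cx+d)^2}\Bigr)e(n\gamma x-mx)\frac{dx}{|cx+d|}.
\end{equation}
Define also a matrix $[a,\gamma]$ indexed by $\bar Z$. Its $(z,z')$ entry is the sum of $a(\tilde z)$ over the lifts $\tilde z\in Z$ of $z$ for which $\gamma\tilde z$ is a lift of $z'$. Each row has finitely many nonzero entries.

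We say that a sequence of matrices $B_N$, extended by zero to $\Z\times\Z$, \emph{has the symbol} $A=\sum_i[a_i,\gamma_i]$ if this sum is finite and independent of $N$, and $\|B_N-\sum_iW(a_i,\gamma_i)\|\to0$.

We use three standard facts of semiclassical analysis on $\R/\Z$ (see \cite[Chapters 4, 5, 9, 14]{Zw}). For $a\in C_c^\infty(\bar Z)$, let $\Op(a)$ send $e(nx)$ to $a(x,n/N)e(nx)$. For an orientation-preserving diffeomorphism $\kappa$, put $U_\kappa f=\sqrt{\kappa'}\,f\circ\kappa$ and $\kappa(x,u)=(\kappa x,u/\kappa'(x))$. Then, in operator norm,
\begin{equation}\label{eq:calculus}
\begin{gathered}
\limsup_{N\to\infty}\|\Op(a)\|\ll\sup|a|,\qquad \Op(a)\Op(b)=\Op(ab)+o(1),\\
U_\kappa\Op(a)U_\kappa^{-1}=\Op(a\circ\kappa)+o(1),
\end{gathered}
\end{equation}
with an absolute implied constant in the first statement.

\begin{proposition}\label{prop:symbol}
Suppose that $B_N$ and $B_N'$ have the symbols $A=\sum_i[a_i,\gamma_i]$ and $A'$.
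\begin{enumerate}
\item[\emph{(a)}] The norms $\|B_N\|$ are bounded, and $B_NB_N'$ has the symbol $AA'$.
\item[\emph{(b)}] We have $N^{-1}\sum_{1\le n\le N}B_N(n,n)\to\int_\Omega A(z,z)\,dz$.
\item[\emph{(c)}] Suppose that $B_N$ is Hermitian, that all $\gamma_i$ lie in $\Gamma$, and that $A$ has norm at most $C_0$ on $\ell^2$ of every generic $\Gamma$-orbit. Then $\limsup\|B_N\|\le C_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Call $(a,\gamma)$ \emph{small} if $a$ is supported over a compact interval $I$ on which $\gamma$ is finite, with $|I|<1$ and $|\gamma I|<1$. Then $\gamma|_I$ extends to a diffeomorphism $\kappa$ of $\R/\Z$, and $W(a,\gamma)$ is the matrix of $U_\kappa\Op(a\circ\kappa^{-1})$. Every pair is a finite sum of small ones. Hence \eqref{eq:calculus} gives the boundedness, and also
\begin{equation}\label{eq:product}
W(a,\gamma)W(b,\delta)=\sum_{h\in\Z}W\bigl(a\cdot(b\circ\tau_h\gamma),\,\delta\tau_h\gamma\bigr)+o(1).
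\end{equation}
The sum is finite. The matrices $[a,\gamma]$ obey the same rule with no error term.

(b) It suffices to treat $W(a,\gamma)$. For $\gamma\in\Gamma_\infty$ we obtain a Riemann sum for the integral of $a$ over $u\le1$. Otherwise $\gamma x-x\notin\Z$ for almost all $x$. For such $x$, the average over $n$ of the integrand in \eqref{eq:W} with $m=n$ tends to $0$ by partial summation. So the limit is $0$ by dominated convergence, and $[a,\gamma](z,z)=0$ almost everywhere.

(c) We use the spectral radius argument familiar from groups of polynomial growth (see \cite{Hu}). Choose $E$ such that $u,u_{\gamma_i}\in[1/E,E]$ and $|s(z,\gamma_i)|\le E$ on $\supp a_i$ for all $i$. By \eqref{eq:product} and \eqref{eq:cocycle}, the terms $(a,\gamma)$ in the symbol $A^k$ of $B_N^k$ are supported where $u,u_\gamma\in[1/E,E]$ and $|s(z,\gamma)|\le kE$. In particular $|c|\le kE^2$.

We have $W(a,\tau_h\gamma\tau_{h'})=W(a\circ\tau_{-h'},\gamma)$, and likewise for $[a,\gamma]$. Hence we may collect the terms into $\sum_\gamma W(a_\gamma,\gamma)$, where $\gamma$ runs over $O(k^2)$ representatives of $\Gamma_\infty\backslash\Gamma/\Gamma_\infty$.

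For $c\ne0$ and generic $z$ we have $a_\gamma(z)=A^k(z,\gamma z)$, because distinct elements of $\Gamma$ send $x$ to distinct points. Thus $|a_\gamma|\le C_0^k$ everywhere, by continuity. Since $|cx+d|\in[1/E,E]$ on its support, each such term splits into $O_E(1)$ small ones. The identity term is $\Op$ of the periodization of $a_1$, which equals $A^k(z,z)$ at generic points. Now \eqref{eq:calculus} gives $\limsup\|B_N\|^k\ll_Ek^2C_0^k$. Take $k$-th roots and let $k\to\infty$.
\end{proof}

\section{The proofs of the main theorems}

Let $d\varpi$ be the following measure on the automorphic spectrum of $\SL_2(\Z)$. The form $u_j$ has parameter $t_j$ and mass $\alpha_j$. A holomorphic Hecke eigenform $f$ of weight $k$ has parameter $t=i(k-1)/2$ and mass $2/L(1,\Ad f)$. The Eisenstein series have parameter $t\in\R$, eigenvalues $\lambda(n)=\sum_{ab=n}(a/b)^{it}$ and density $\pi^{-1}|\zeta(1+2it)|^{-2}dt$. All eigenvalues $\lambda(n)$ are real and are $O_n(1)$.

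For fixed $m$ and $n$, Bruggeman in \cite{Br} and Kuznetsov in \cite{Ku} proved
\begin{equation}\label{eq:orth}
\sum_{t_j\le T}\alpha_j\lambda_j(m)\lambda_j(n)=\delta_{m=n}\frac{T^2}{\pi^2}+o(T^2).
\end{equation}
For $m=n$ the error is $O((Tn)^\epsilon(T+n^{1/2}))$ uniformly, by \cite[Theorem 6]{Ku}.

Write $\hat g(s)=\int g(v)e(vs)dv$. We call a real Schwartz function $g$ \emph{admissible} if $\hat g$ is supported in $[-\sigma_0,\sigma_0]$ for some $\sigma_0>1$. For such $g$ and $m,n\ge1$, define
\begin{align*}
K_g(m,n)&=\frac1{4N}\int g\Bigl(\frac{t^2}{4\pi^2N}\Bigr)\lambda(m)\lambda(n)\,d\varpi,\\
G_g(m,n)&=\hat g(0)\delta_{m=n}+\sum_{c\ge1}\frac{S(m,n;c)}{\sqrt{2c}\,(mn)^{1/4}}\sum_\pm e\Bigl(\mp\Bigl(\frac{2\sqrt{mn}}c+\frac18\Bigr)\Bigr)\hat g\Bigl(\pm\frac{cN}{\sqrt{mn}}\Bigr),
\end{align*}
where $S(m,n;c)$ is the Kloosterman sum. For real $\rho\in C_c^\infty(0,\infty)$, let $P_\rho$ be the diagonal matrix with entries $\rho(n/N)$. The next theorem is our input from the Kuznetsov formula. Its proof occupies Sections \ref{sec:kuz} and \ref{sec:proof}.

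\begin{theorem}\label{thm:kuz}
Let $g$ be admissible.
\begin{enumerate}
\item[\emph{(a)}] For fixed $C_1$, the restrictions to $m,n\le C_1N$ satisfy $\|K_g-G_g\|\ll N^{-1/5}$.
\item[\emph{(b)}] The matrix $P_{\rho_1}K_gP_{\rho_2}$ has a symbol $A=\sum_i[a_i,\gamma_i]$ with all $\gamma_i\in\Gamma$. For generic $z$ and $\gamma,\delta\in\Gamma$, we have
\[
A(\gamma z,\delta z)=\rho_1(u_\gamma)\rho_2(u_\delta)\,\hat g\bigl(s(z,\delta)-s(z,\gamma)\bigr).
\]
\end{enumerate}
\end{theorem}

Unless stated otherwise, we work in the range \eqref{eq:range} for the rest of this section. Given a small $\varepsilon>0$, fix an admissible $g$ with
\begin{equation}\label{eq:majorant}
\mathbf 1_{[0,\beta+\varepsilon]}(v)\le g(v)\le\mathbf 1_{[-\varepsilon,\beta+2\varepsilon]}(v)+\frac{\varepsilon}{1+v^2}.
\end{equation}
For instance, approximate a suitable bump function in the Schwartz topology by an admissible function, and take the square. On $m,n\le N$ the matrix $K_g-K$ is positive semidefinite for large $N$. Theorem \ref{thm:kuz}(a) gives $N^{-1}\tr K_g\to\hat g(0)$, and the uniform version of \eqref{eq:orth} gives $N^{-1}\tr K\to\beta$. Hence the trace norm satisfies
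\begin{equation}\label{eq:tracenorm}
\|K_g-K\|_1\ll\varepsilon N.
\end{equation}
We also use the standard inequality, for Hermitian $B,B'$ and $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{eq:perturb}
|\tr\varphi(B)-\tr\varphi(B')|\ll_\varphi\min\bigl(\|B-B'\|_1,\ \rank(B-B')\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Take $\rho$ supported in $(0,1)$ and equal to $1$ on $[\varepsilon,1-\varepsilon]$. Let $B_N$ be the $N\times N$ matrix $P_\rho K_gP_\rho$. By \eqref{eq:tracenorm} and \eqref{eq:perturb}, we have $\tr\varphi(K)=\tr\varphi(B_N)+O_\varphi(\varepsilon N)$. By Theorem \ref{thm:kuz}(b) and Proposition \ref{prop:symbol}, for every $k\ge1$,
\[
\frac1N\tr B_N^k\to\int_\Omega\Phi_k(z)\,dz,\qquad
\Phi_k(z)=\sum_{\gamma_2,\dots,\gamma_k\in\Gamma_\infty\backslash\Gamma}\ \prod_{i=1}^k\rho(u_{\gamma_i})^2\,\hat g\bigl(s(z,\gamma_{i+1})-s(z,\gamma_i)\bigr),
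\]
where $\gamma_1=\gamma_{k+1}=1$. The sum is locally finite by \eqref{eq:cocycle}, so $\Phi_k$ is continuous and compactly supported.

We treat the Farey matrix in the same way. By Poisson summation,
\[
F_g(r,r'):=\frac1{Q^2}\sum_{\ell\in\Z}g\Bigl(\frac\ell{Q^2}\Bigr)e(\ell(r'-r))=\sum_{h\in\Z}\hat g\bigl(Q^2(r'-r+h)\bigr).
\]
The matrix $F_g-F$ is positive semidefinite with trace $O(\varepsilon Q^2)$. Multiply $F_g$ on both sides by the diagonal matrix with entries $\rho(q^2/Q^2)$, and call the result $B_Q'$. Then $\tr\varphi(F)=\tr\varphi(B_Q')+O_\varphi(\varepsilon Q^2)$.

By Lemma \ref{lem:farey}, the $(r,r)$ entry of $(B_Q')^k$ equals $\Phi_k(z_r)$ once $Q^2>k\sigma_0$, and its mean over $r$ tends to $\int_\Omega\Phi_k$. Both $B_N$ and $B_Q'$ have bounded norm, so their eigenvalue distributions have the same limit. Letting $\varepsilon\to0$ proves the first assertion.

It follows that $\liminf\|K\|\ge\max\supp\mu_\beta\ge C(\beta)$, by Proposition \ref{prop:mu}(a). In view of Lemma \ref{lem:C}, it remains to show $\limsup\|K\|\le C(\beta)$.

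On $m,n\le N$ we have $\|K\|\le\|K_g\|=\|G_g\|+o(1)$. If $\min(m,n)\le N/\sigma_0^2$, then $G_g(m,n)=\hat g(0)\delta_{m=n}$. Put $\theta=1+\varepsilon$, and now take $0\le\rho\le1$ supported in $(0,\theta)$ and equal to $1$ on $[\sigma_0^{-2},1]$. Then
\[
\|K\|\le\max\bigl(\hat g(0),\|P_\rho K_gP_\rho\|\bigr)+o(1),\qquad \hat g(0)\le C(\beta)+O(\varepsilon).
\]
On the orbit of a generic $z=(x,u)$, the symbol of $P_\rho K_gP_\rho$ is the matrix of the form
\[
\int_\R g(v)\Bigl|\sum_\gamma b_\gamma\rho(u_\gamma)e(v\,s(z,\gamma))\Bigr|^2dv.
\]
The frequencies that occur lie in $\theta^{-1}\cP(x,u/\theta)$. By \eqref{eq:C} and \eqref{eq:majorant}, this form has norm at most $\theta C(\beta+3\varepsilon)+O(\varepsilon)$. Apply Proposition \ref{prop:symbol}(c) and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Passing to subsequences, we may assume $T^2/(4\pi^2N)\to\beta\in[0,\infty]$. For $0<\beta<\infty$ both assertions follow from Theorem \ref{thm:law}. Note that $\Delta$ is nondecreasing in each variable. If $\beta=0$, increase $T$ until the ratio tends to $\varepsilon$. If $\beta=\infty$, increase $N$ until it tends to $1/\varepsilon$. In both cases $T^2/\pi^2+4N$ grows by a factor $1+\varepsilon+o(1)$, and we let $\varepsilon\to0$.
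\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
Put $T^2=12(1-\varepsilon)N$ and $N'=\lfloor(1-2\varepsilon)N\rfloor$. By Weyl's law, $t_j\le T$ implies $j\le N$ for large $N$. The pair $(T,N')$ satisfies \eqref{eq:range} with $\beta>3/\pi^2$. By Theorem \ref{thm:law} and Proposition \ref{prop:mu}(b), the corresponding matrix $K$ has rank $(1+o(1))N'$.
\end{proof}

To remove the weight we follow Luo in \cite{Lu} and expand $L(1,\Ad u_j)$ in a Dirichlet series. As in \cite{BZ}, the individual convexity bound is enough for the remainder. Put
\[
D_j=\frac{L(1,\Ad u_j)}{\zeta(2)},\qquad D_j^V=\sum_{\ell\le V}\frac{\lambda_j(\ell^2)}\ell,
\]
so that $\alpha_jD_j=12/\pi^2$.

\begin{lemma}\label{lem:adjoint}
For fixed $V\ge1$ we have $\limsup_{T\to\infty}T^{-2}\sum_{t_j\le T}\alpha_j|D_j-D_j^V|^2\ll1/V$.
\end{lemma}

\begin{proof}
The function $L(s,\Ad u_j)=\zeta(2s)\sum_\ell\lambda_j(\ell^2)\ell^{-s}$ is entire. It satisfies the convexity bound $L(\frac12+i\tau,\Ad u_j)\ll(1+|\tau|)T^{1/2+\epsilon}$. With $X=T^{3/2}$, Mellin inversion and a shift to the critical line give
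\[
D_j=\sum_{\ell\ge1}\frac{\lambda_j(\ell^2)}\ell\exp(-\ell/X)+O(T^{-1/4+\epsilon}).
\]
The terms $\ell\le V$ contribute $D_j^V+O_V(1/X)$. By Theorem \ref{thm:sharp}, the block $Y<\ell\le2Y$ has weighted $\ell^2$-norm $\ll(T+Y)Y^{-1/2}\exp(-Y/X)$. The sum of these norms over $Y=2^iV$, $i\ge0$, is $\ll TV^{-1/2}+X^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:natural}]
The matrix $H$ is obtained by inserting the factor $D_j$ in $K$. Let $H^V$ and $H_g^V$ be obtained by inserting $\sum_{\ell\le V}\lambda(\ell^2)/\ell$ in $K$ and $K_g$.

Lemma \ref{lem:adjoint} with $V=1$ gives $\sum_{t_j\le T}\alpha_jD_j^2\ll T^2$. The forms with $|D_j-D_j^V|>V^{-1/4}$ have total weight $O(T^2V^{-1/2})$. Since $\alpha_jD_j$ is constant, their number is $O(T^2V^{-1/4})$ by Cauchy--Schwarz. So $H-H^V$ is the sum of a matrix of rank $O(NV^{-1/4})$ and a matrix of norm at most $V^{-1/4}\|K\|$. As $\|H^V\|\ll_V1$, the eigenvalue distributions of $H$ are tight.

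The matrix $H_g^V-H^V$ lies between $\pm O_V(1)(K_g-K)$. With $\rho$ supported in $(0,1)$ and equal to $1$ on $[\varepsilon,1-\varepsilon]$, we obtain from \eqref{eq:tracenorm} and \eqref{eq:perturb}
\begin{equation}\label{eq:approxH}
\limsup\frac1N\bigl|\tr\varphi(H)-\tr\varphi(P_\rho H_g^VP_\rho)\bigr|\ll_\varphi V^{-1/4}+O_V(\varepsilon).
\end{equation}

By the Hecke relations, $H_g^V=\mathsf DK_g$, where
\[
(\mathsf Db)(m)=\sum_{\ell\le V}\frac1\ell\sum_{f\mid(\ell^2,m)}b\Bigl(\frac{m\ell^2}{f^2}\Bigr).
\]
Choose $\chi_\ell\in C_c^\infty(\R)$ with $\hat\chi_\ell(0)=1$ and $\hat\chi_\ell=0$ on $\ell^{-2}\Z\setminus\{0\}$. Put $a_\ell(x,u)=\chi_\ell(x)\rho(u)$ and $\gamma_{\ell,f,h}=\left(\begin{smallmatrix}f/\ell&h/\ell\\0&\ell/f\end{smallmatrix}\right)$. Then \eqref{eq:W} gives
\[
W(a_\ell,\gamma_{\ell,f,h})_{mn}=\frac f\ell\,\rho\Bigl(\frac mN\Bigr)e\Bigl(\frac{mh}f\Bigr)\delta_{n=m\ell^2/f^2}.
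\]
Summing over $h$ modulo $f$ detects $f\mid m$, so
\[
P_\rho\mathsf D=\sum_{\ell\le V}\sum_{f\mid\ell^2}\frac1{f^2}\sum_{h=1}^fW(a_\ell,\gamma_{\ell,f,h}).
\]
If $\rho_1=1$ on a large enough compact interval, then $P_\rho H_g^VP_\rho=(P_\rho\mathsf D)(P_{\rho_1}K_gP_\rho)$. This Hermitian matrix therefore has a symbol. By Proposition \ref{prop:symbol}(a) and (b), its eigenvalue distribution tends to a limit that depends only on $V$, $g$ and $\rho$. Let $\varepsilon\to0$ and then $V\to\infty$ in \eqref{eq:approxH}. This proves that $\nu_\beta$ exists.

For the support, fix $R\ge1$ and let $\mathcal E$ be the set of $j$ with $t_j\le T$ and $D_j>R$. We claim that $\#\mathcal E\gg_RT^2$. Choose a squarefree $q$ with $\sum_{\ell\mid q}1/\ell>R+1$, and note that $\lambda_j(q)^2=\sum_{\ell\mid q}\lambda_j(\ell^2)$. By \eqref{eq:orth} and Lemma \ref{lem:adjoint},
\[
\frac{\pi^2}{T^2}\sum_{t_j\le T}\alpha_j\lambda_j(q)^2(D_j-R)\to\sum_{\ell\mid q}\frac1\ell-R>1.
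\]
Only the terms with $j\in\mathcal E$ are positive, and each is $O_q(1)$. This proves the claim.

Let $K_{\mathcal E}$ be the part of $K$ coming from $\mathcal E$. We have $\sum_n\lambda_j(n)^2n^{-s}=\zeta(s)L(s,\Ad u_j)/\zeta(2s)$. A smooth minorant of the sum and the convexity bound give
\[
\sum_{n\le N}\lambda_j(n)^2\ge\tfrac23ND_j-O(N^{1/2}T^{1/2+\epsilon})\ge\tfrac12ND_j\qquad(j\in\mathcal E).
\]
Hence $\tr K_{\mathcal E}\ge\#\mathcal E/7$. Also $\rank K_{\mathcal E}\le\#\mathcal E$ and $\|K_{\mathcal E}\|\ll1$. So $\gg\#\mathcal E$ eigenvalues of $K_{\mathcal E}$ are at least $1/14$. Since $H\ge RK_{\mathcal E}$, we conclude that $\nu_\beta([R/14,\infty))>0$.
\end{proof}

\section{The Kuznetsov formula}\label{sec:kuz}

Define
\[
\mathcal B_t(x)=\frac{\pi i}{2\sinh\pi t}\bigl(J_{2it}(x)-J_{-2it}(x)\bigr),\qquad
\tilde\phi(t)=\int_0^\infty\mathcal B_t(x)\phi(x)\frac{dx}x.
\]
For $t=i(k-1)/2$ with $k$ even, we have $\mathcal B_t=\pi i^kJ_{k-1}$. For $\phi\in C_c^\infty(0,\infty)$ and $m,n\ge1$, the Kuznetsov formula (see \cite{Ku} and \cite[Theorem 1]{DI}) reads
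\begin{equation}\label{eq:kuznetsov}
\sum_{c\ge1}\frac{S(m,n;c)}c\,\phi\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr)=\int\tilde\phi(t)\lambda(m)\lambda(n)\,d\varpi.
\end{equation}
For error terms we use \cite[Theorem 2]{DI}, which gives for $U,M\ge1$
\begin{equation}\label{eq:DI}
\int_{|t|\le U}\Bigl|\sum_{n\le M}a_n\lambda(n)\Bigr|^2d\varpi\ll M^\epsilon(U^2+M)\sum_{n\le M}|a_n|^2.
\end{equation}
In our range, $\phi\mapsto\tilde\phi$ is close to a Fourier transform in the variable $t^2$.

\begin{lemma}\label{lem:bessel}
Let $a$ be smooth and supported in $[\frac12,2]$, let $Y$ be large, and put
\[
\phi(x)=\frac{2Y}\pi\sqrt{\frac{2\pi}x}\,\Re\Bigl(e^{-i(x+\pi/4)}a\Bigl(\frac Yx\Bigr)\Bigr).
\]
For every spectral parameter $t$, with $v=t^2/(\pi Y)\in\R$, we have
\[
\tilde\phi(t)=2\Re\int_0^\infty a(s)e(-vs)\,ds+O\bigl(Y^{-1/4}(1+|v|)^{-2}\bigr).
\]
The implied constant depends only on bounds for finitely many derivatives of $a$.
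\end{lemma}

\begin{proof}
Suppose first that $|v|\le Y^{1/6}$. We use the Liouville--Green method. Put $\xi=4t^2+\frac14$. The real function $y(x)=\sqrt{x/2\pi}\,\mathcal B_t(x)$ satisfies $y''+(1+\xi/x^2)y=0$. By Hankel's expansion, $y'+iy=ie^{i(x+\pi/4)}+o(1)$ as $x\to\infty$.

Let $\theta(x)=x-\xi/(2x)$ and $w=(y'+i\theta'y)e^{-i\theta}$. Then $w(\infty)=ie^{i\pi/4}$ and
\[
w'=\Bigl(\frac{\xi^2}{4x^4}-\frac{i\xi}{x^3}\Bigr)ye^{-i\theta}.
\]
For $x\ge Y/2$ we have $\theta'=1+O((1+|v|)/Y)$, so $|y|\ll|w|$. Gronwall's inequality gives $w(x)=w(\infty)+O((1+|v|)^2/Y)$. Taking the imaginary part of $we^{i\theta}$, we obtain
\[
\mathcal B_t(x)=\sqrt{\frac{2\pi}x}\Bigl(\cos\Bigl(x+\frac\pi4-\frac{2\pi vY}x\Bigr)+O\Bigl(\frac{(1+|v|)^2}Y\Bigr)\Bigr).
\]
Insert this in $\tilde\phi(t)$. The terms without a factor $e^{\pm2ix}$ give the stated main term after the substitution $s=Y/x$. The others are $O((1+|v|)/Y)$ by one integration by parts. The total error $O((1+|v|)^2/Y)$ is acceptable.

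Now suppose that $|v|>Y^{1/6}$, so that the main term is negligible. The operator $\mathcal D=(x\partial_x)^2+x^2$ is symmetric for $dx/x$. It satisfies $\mathcal D\mathcal B_t=-4t^2\mathcal B_t$ and
\[
\mathcal D\bigl(x^{-1/2}e^{\pm ix}b\bigr)=x^{-1/2}e^{\pm ix}\bigl(x^2b''\pm2ix^2b'+b/4\bigr).
\]
Thus $\mathcal D^7\phi\ll Y^{7+1/2}$. Moreover $\mathcal B_t\ll1$ for $|t|\ge1$. Indeed $|J_{k-1}|\le1$, and Poisson's integral gives $|J_{2it}(x)|\le\sqrt{\cosh2\pi t}$ for real $t$. Therefore $\tilde\phi(t)\ll Y^{1/2}|v|^{-7}\ll Y^{-1/3}|v|^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:kuz}}\label{sec:proof}

(a) We may assume that $\sigma_0$ is a power of $2$. Fix a real even $\psi\in C_c^\infty(\R)$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For $\sigma,\delta\le\sigma_0$ in $2^\Z$, define admissible functions by
\[
\hat g_\sigma(s)=\hat g(s)\bigl(\psi(s/\sigma)-\psi(2s/\sigma)\bigr),\qquad \hat f_\delta(s)=\hat g(s)\psi(s/\delta).
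\]
Then $g=f_\delta+\sum_{\delta<\sigma\le\sigma_0}g_\sigma$.

Apply Lemma \ref{lem:bessel} with $Y=4\pi N/\sigma$ and $a(s)=\hat g_\sigma(\sigma s)$ for $s>0$. The derivatives of $a$ are bounded uniformly in $\sigma$. Multiply \eqref{eq:kuznetsov} by $\sigma/(4N)$. The left side becomes exactly $G_{g_\sigma}(m,n)$, and the main term of the lemma contributes $K_{g_\sigma}(m,n)$ to the right side. We bound the error term by \eqref{eq:DI} in the ranges $1+|t|^2/Y\asymp2^i$. This gives
\[
\|K_{g_\sigma}-G_{g_\sigma}\|\ll\frac\sigma N\,Y^{-1/4}\sum_{i\ge0}4^{-i}N^\epsilon(2^iY+N)\ll\sigma^{1/4}N^{-1/5}.
\]
The sum over $\sigma$ is $O(N^{-1/5})$ uniformly in $\delta$.

It remains to show that $K_{f_\delta}(m,n)-G_{f_\delta}(m,n)\to0$ as $\delta\to0$ with $N,m,n$ fixed. For small $\delta$ we have $G_{f_\delta}(m,n)=\hat g(0)\delta_{m=n}$. Push the measure $(4N)^{-1}\lambda(m)\lambda(n)\,d\varpi$ forward by $v=t^2/(4\pi^2N)$. Its distribution function, measured from $0$, is $\delta_{m=n}v+o(|v|)$ as $v\to\pm\infty$. For positive $v$ this follows from \eqref{eq:orth} and $\zeta(1+2it)^{-1}\ll\log(2+|t|)$. For negative $v$ it follows from the Petersson formula, by which weight $k$ contributes $(k-1)\pi^{-2}(\delta_{m=n}+o(1))$ to $\int\lambda(m)\lambda(n)\,d\varpi$.

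The function $\delta^{-1}f_\delta(v/\delta)$ has Fourier transform $\hat g(\delta s)\psi(s)$. So it converges in the Schwartz space to a function with integral $\hat g(0)$. Integration by parts now gives $K_{f_\delta}(m,n)\to\hat g(0)\delta_{m=n}$.

\medskip
(b) By (a), we may replace $K_g$ with $G_g$. The term $\hat g(0)\delta_{m=n}$ contributes exactly $W(a_1,1)$, where $a_1(x,u)=\hat g(0)\rho_1(u)\rho_2(u)\chi(x)$ and $\chi\in C_c^\infty(\R)$ satisfies $\sum_h\chi(x+h)=1$.

Let $\gamma$ run over representatives of $\Gamma_\infty\backslash\Gamma/\Gamma_\infty$ with $c\ge1$, and put
\[
a_\gamma(z)=\rho_1(u)\rho_2(u_\gamma)\,\hat g(s(z,\gamma)).
\]
These functions are smooth and compactly supported in $cx+d\ne0$. By \eqref{eq:cocycle}, only finitely many are nonzero, and $[a_1,1]+\sum_\gamma[a_\gamma,\gamma]$ has the entries stated in the theorem.

Substitute $y=cx+d$ in \eqref{eq:W}. With $d\bar d\equiv1\pmod c$, we get
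\[
W(a_\gamma,\gamma)_{mn}=\frac1c\,e\Bigl(\frac{md+n\bar d}c\Bigr)\int_\R a_\gamma\Bigl(\frac{y-d}c,\frac n{Ny^2}\Bigr)e\Bigl(-\frac{my+n/y}c\Bigr)\frac{dy}{|y|}.
\]
This vanishes unless $n/N\in\supp\rho_2$. Fix a compact neighborhood of $\supp\rho_1$ in $(0,\infty)$. If $m/N$ lies outside it, the derivative of the phase is $\gg N+|m|$ on the support, so the integral is $O((N+|m|)^{-2})$.

Otherwise the stationary points are $y=\pm\sqrt{n/m}$. There we have $u=m/N$, $u_\gamma=n/N$ and $s(z,\gamma)=\pm cN/\sqrt{mn}$. The phase equals $\mp2\sqrt{mn}/c$, and its second derivative is $\mp2\sqrt{mn}/(cy^2)$. Stationary phase gives
\[
W(a_\gamma,\gamma)_{mn}=\frac{\rho_1(\frac mN)\rho_2(\frac nN)}{\sqrt{2c}\,(mn)^{1/4}}\,e\Bigl(\frac{md+n\bar d}c\Bigr)\sum_\pm e\Bigl(\mp\Bigl(\frac{2\sqrt{mn}}c+\frac18\Bigr)\Bigr)\hat g\Bigl(\pm\frac{cN}{\sqrt{mn}}\Bigr)+O(N^{-3/2}).
\]
The sum over $d$ modulo $c$ produces $S(m,n;c)$, so the main terms add up to the Kloosterman part of $P_{\rho_1}G_gP_{\rho_2}$. The errors form a matrix of Hilbert--Schmidt norm $O(N^{-1/2})$. This completes the proof. \qed

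\end{document}
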